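\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\weyl}{\mathsf{w}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Harm}{Harm}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\par\medskip}

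\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{$L^2$-cohomology of mixed Hodge modules on infinite coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with a Galois covering, and let $M$ be a mixed Hodge module on $X$. We prove the conjecture of Eyssidieux that the reduced $L^2$-cohomology of $M$ on the covering has a mixed Hodge structure. For pure $M$, we also prove the Hard Lefschetz Theorem and the Hodge--Riemann relations for every K\"ahler class. The starting point is Mochizuki's comparison of the filtered de Rham complex with the $L^2$-complex, which we extend to coefficients in a Hilbert space.
\end{abstract}

\section{Introduction}

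\subsection{$L^2$-cohomology of infinite coverings and Hodge structure}

Let $X$ be a K\"ahler manifold, and let $\pi:\widetilde X\to X$ be a Galois covering with countable group $\Gamma$. If $X$ is compact, the space of $L^2$ harmonic forms on $\widetilde X$ has finite von Neumann dimension \cite{At}, and it has the Hodge and Lefschetz decompositions. Gromov \cite{Gr} used this to determine the signs of the numbers $\chi(X,\Omega^p_X)$ for K\"ahler hyperbolic $X$. Eyssidieux \cite{Ey2} proposed an extension of the theory to singular varieties and degenerating coefficients, in terms of Saito's mixed Hodge modules \cite{Sa1,Sa2}.

Let $\cN$ be the von Neumann algebra of $\Gamma$, and let $\cU$ be the algebra of operators affiliated with $\cN$. The covering defines a local system $\LL$ of right $\cN$-modules on $X$ with fiber $\ell^2\Gamma$. Let $\cO_X(\LL)$ be the $\cD_X$-module of holomorphic sections of the corresponding flat Hilbert bundle.

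In this paper, Hodge modules have real coefficients, and they are (graded) polarizable. Let $M$ be a mixed Hodge module on $X$ with compact support. We write $(\cM,F)$ for its filtered $\cD_X$-module, $P$ for its perverse sheaf and $W$ for its weight filtration. The complex
\[
\DR^{(2)}(M):=\DR\bigl(\cM\otimes_{\cO_X}\cO_X(\LL)\bigr)
\]
inherits a decreasing filtration $F^p=F_{-p}$. The natural morphism $P\otimes_{\R}\LL\to\DR^{(2)}(M)$ is a quasi-isomorphism \cite{Ey2}. We put
\[
H^k_{(2)}(M):=H^k(X,P\otimes_{\R}\LL)=H^k\bigl(X,\DR^{(2)}(M)\bigr),
\qquad
\HH^k(M):=H^k_{(2)}(M)\otimes_{\cN}\cU .
\]
The tensor product with $\cU$ is an algebraic way of passing to the reduced $L^2$-cohomology. Both modules have a real structure coming from $P$, and a filtration $F$ coming from $\cM$. Let $W_{j+k}\HH^k(M)$ be the image of $\HH^k(W_jM)$.

\begin{conj}[Eyssidieux {\cite[Conjecture 3]{Ey2}}]
\label{conj}
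Let $X$ be compact. Then $(\HH^k(M),W,F)$ is a mixed Hodge structure in the category of $\cU$-modules. It is pure if $M$ is pure.
\end{conj}

\subsection{Main result and some consequences}

\subsubsection{Main result}

We prove Conjecture \ref{conj} for every $\Gamma$ and every $M$. Only the support of $M$ is required to be compact.

\begin{thm}[\S\ref{ss:pure}, \S\ref{ss:mixed}]
\label{thm:A}
Let $M$ be a mixed Hodge module with compact support on a K\"ahler manifold $X$. Then $(\HH^k(M),W,F)$ is a mixed Hodge structure over $\cU$. After the tensor product with $\cU$, the spectral sequence of $F$ degenerates at $E_1$, and that of $W$ degenerates at $E_2$.
\end{thm}

If $M$ is pure, a polarization induces a sesqui-linear pairing $Q$ between $\HH^{-k}(M)$ and $\HH^k(M)$. Let $L_\omega$ denote the cup product with a class $\omega\in H^2(X,\R)$.

\begin{thm}[\S\ref{sec:HL}]
\label{thm:B}
Suppose moreover that $M$ is pure of weight $w$ and polarized. For any K\"ahler class $\omega$ on $X$, the tuple $(\HH^\bullet(M),L_\omega,Q)$ is a polarized Hodge--Lefschetz structure of weight $w$ over $\cU$. That is, $L_\omega^k:\HH^{-k}(M)\to\HH^k(M)(k)$ is an isomorphism for $k\geq 0$, and the Hodge--Riemann relations hold on the primitive parts.
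\end{thm}

\subsubsection{The unreduced cohomology}

In the pure case, we can also describe the two filtrations $F$ and $\overline F$ before the tensor product with $\cU$.

\begin{thm}[\S\ref{ss:pure}]
\label{thm:C}
Let $M$ be pure of weight $w$ with compact support.
\begin{itemize}
\item The morphisms $H^k(X,F^p\DR^{(2)}(M))\to H^k_{(2)}(M)$ are injective.
\item Put $H'=\sum_{p+q=w+k}F^p\cap\overline F{}^q\subset H^k_{(2)}(M)$. Then $F$ and $\overline F$ induce a Hodge structure of weight $w+k$ on $H'$, and a Hodge structure of weight $w+k-1$ on $H^k_{(2)}(M)/H'$.
\end{itemize}
\end{thm}

The quotient can be non-zero (Example \ref{ex}), so the tensor product with $\cU$ cannot be omitted from Theorem \ref{thm:A}.

\subsubsection{Singular varieties}

The following extension of Deligne's theory was also expected in \cite{Ey2}.

\begin{cor}[\S\ref{ss:sing}]
\label{cor:sing}
Let $Z$ be a complex projective variety with a Galois covering, and let $Z^\circ\subset Z$ be Zariski open. Then $H^k(Z^\circ,\LL)\otimes_{\cN}\cU$ has a canonical mixed Hodge structure, which is compatible with the pull back by morphisms of pairs $(Z',Z'^\circ)\to(Z,Z^\circ)$. If $Z$ is irreducible, $IH^\bullet(Z,\LL)\otimes_{\cN}\cU$ is a polarized Hodge--Lefschetz structure for any ample class.
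\end{cor}

\subsubsection{Signs of Euler characteristics}

\begin{cor}[\S\ref{ss:sign}]
\label{cor:sign}
Let $(X,\omega)$ be a compact connected K\"ahler manifold. Suppose that, on the universal covering, $\pi^*\omega=d\beta$ for a $1$-form $\beta$ of at most linear growth. Then, for any mixed Hodge module $M$ on $X$ and any $p$,
\[
\chi\bigl(X,\Gr_F^p\DR(M)\bigr)=\d 
 im_{\cU}\Gr_F^p\HH^0(M)\geq 0 .
\]
\end{cor}

The hypothesis holds if $X$ is K\"ahler hyperbolic \cite{Gr}, or if it has non-positive sectional curvature \cite{CX,JZ}. Those papers treat constant $M$. The inequality for all $M$ was conjectured for aspherical projective manifolds by Arapura, Maxim and Wang \cite{AMW}. For abelian varieties it follows from the work of Popa and Schnell \cite{PS}.

\subsection{Related works}

The $L^2$-cohomology of coherent sheaves is due to Campana and Demailly \cite{CD} and to Eyssidieux \cite{Ey1}. Dingoyan \cite{Di} constructed mixed Hodge structures, modulo torsion, for the complement of a normal crossing divisor. Eyssidieux \cite{Ey2} proved his conjecture in several cases built from variations of Hodge structure which do not degenerate. Jean \cite{Je} studied degenerating variations on curves, extending the theorem of Zucker \cite{Zu}. He also allows the covering to ramify at the punctures, which we do not. To our knowledge, Conjecture \ref{conj} was open in general as soon as the support of $M$ has dimension at least two.

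For $\Gamma=\{1\}$, our theorems are due to Saito \cite{Sa1,Sa2,Sa3} and Mochizuki \cite{Mo}, on the basis of \cite{CKS,KK1,KK2}.

\subsection{An outline of the proof}

\subsubsection{The Hodge filtration}

The essential case is that of a polarized variation of Hodge structure on the complement of a normal crossing divisor in a compact K\"ahler manifold $Y$. Harmonic forms for a Poincar\'e type metric give a Hodge structure. The conjecture, however, concerns the filtration defined by the $\cD$-module. The topological characterization of the intersection complex does not relate the two filtrations.

For $\Gamma=\{1\}$, their equality was announced by Kashiwara and Kawai \cite{KK1} and proved by Mochizuki \cite{Mo}. His idea is to work on a real blow up of $Y$ on which the ratios of the functions $\log|z_i|$ have limits. There, the de Rham complex and the $L^2$-complex have a common subcomplex, defined by weight filtrations. It becomes quasi-isomorphic to both after the push-forward to $Y$.

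We use this explicit form of the comparison. At each point of $Y$, it is a morphism of finite \v Cech complexes whose terms are countable limits of Hilbert spaces. Baire's theorem then provides bounded linear solution operators, and these act on forms with values in $\ell^2\Gamma$. This gives the filtered comparison on the covering (\S\ref{sec:comp}), from which Theorems \ref{thm:A} and \ref{thm:C} follow (\S\ref{sec:MHS}).

\subsubsection{The Lefschetz operator}

A K\"ahler class on $X$ is no longer K\"ahler on a resolution of the support of $M$. In \cite{Sa3,Mo}, this is overcome with the theory of nilpotent orbits in several variables, which we do not have over $\cU$. We use instead a deformation to the normal cone whose special fiber contains the resolution. On the other components, induction gives the Hodge--Riemann relations up to a submodule of arbitrarily small von Neumann dimension. We show that the weight spectral sequence argument of Saito \cite{Sa1} and of Guill\'en and Navarro Aznar \cite{GN} tolerates such errors (\S\ref{sec:HL}).

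\section{Preliminary}

A manifold which maps to $X$ is given the induced covering, which may be disconnected. The pull back of $\LL$ is again denoted by $\LL$.

\subsection{Modules over $\cU$}

\subsubsection{Finite modules}
\label{ss:U}

We refer to \cite[Chapter 8]{Lu} for the following facts. The ring $\cU$ is von Neumann regular, it is an Ore localization of $\cN$, and $\cN\subset\ell^2\Gamma\subset\cU$. Thus $\otimes_{\cN}\cU$ is exact, and $\ell^2\Gamma\otimes_{\cN}\cU=\cU$. We call a finitely generated projective $\cU$-module \emph{finite}. Finite modules form a semisimple abelian category with an additive real dimension, which vanishes only on $0$. For a bounded complex of finitely generated Hilbert $\cN$-modules, the cohomology and the reduced cohomology become equal after $\otimes_{\cN}\cU$.

A Hermitian form on a finite module is given by a self-adjoint affiliated operator. Its signature is the difference of the dimensions of the positive and negative spectral subspaces.

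Let $P$ be a constructible complex with compact support. By a triangulation, $C(P):=R\Gamma_c(\widetilde X,\pi^{-1}P_{\C})$ is represented by a bounded complex of finitely generated free $\C\Gamma$-modules. We have
\[
H^k(X,P\otimes\LL)=H^k\bigl(C(P)\otimes_{\C\Gamma}\ell^2\Gamma\bigr).
\]
Hence $\HH^k(M)=H^k(C(P)\otimes_{\C\Gamma}\cU)$ is finite. By Poincar\'e--Verdier duality, a polarization identifies $C(P)$ with its conjugate dual over $\C\Gamma$. This defines the pairing $Q$, and shows that it is non-degenerate.

\subsubsection{Hodge--Lefschetz structures}
\label{ss:HLS}

Complex conjugation on $\C\Gamma$ extends to $\cU$. A real structure on a module is an involution which is semilinear for it. Pure and mixed Hodge structures over $\cU$ are finite modules with a real structure and with filtrations by submodules, subject to the usual conditions.

Let $V=\bigoplus V^k$ be a finite module, where $V^k$ is a Hodge structure of weight $w+k$. Let $L:V^k\to V^{k+2}(1)$ be morphisms. Let $Q$ be a non-degenerate sesqui-linear pairing between $V^{-k}$ and $V^k$, compatible with $L$ and with the Hodge structures. The signs are those of \cite[\S4.2, \S5.3]{Sa1}. They depend only on degrees and weights, not on $\Gamma$, and we include them in $Q$. With the Weil operator $C$, we obtain Hermitian forms
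\[
q_k(x,y)=Q(Cx,L^ky)\qquad(x,y\in V^{-k},\ k\geq0).
\]
The \emph{Lefschetz condition} is that all $L^k:V^{-k}\to V^k$ are isomorphisms. We call $(V,L,Q)$ \emph{polarized} if, in addition, $q_k$ is positive definite on the primitive part $V^{-k}_{\rm prim}=V^{-k}\cap\Ker L^{k+1}$.

Under the Lefschetz condition, $SL_2$ acts on $V$. Let $\weyl$ be the Weyl element. The \emph{Hodge form} $h(x,y)=Q(Cx,\weyl y)$ is Hermitian and non-degenerate. The summands $L^iV^{-k}_{\rm prim}$ are orthogonal for $h$, and on each of them $h$ is a positive multiple of $q_k$. We call the dimension of the negative part of $h$ the \emph{defect}. It bounds the dimension of any submodule on which $h\leq0$. It vanishes exactly when $V$ is polarized.

For a bigraded module with two commuting operators, we use the action of $SL_2\times SL_2$ and the product of the two Weyl elements. If such a module is polarized, it is also polarized for the total degree and the sum of the operators.

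\subsection{Tensor product with a Hilbert space}

\subsubsection{Countable limits of Hilbert spaces}

An \emph{ind-Hilbert space} $V$ is a sequence $V_1\to V_2\to\cdots$ of Hilbert spaces and bounded maps. Morphisms are those of ind-objects. By Baire's theorem, a morphism is determined by the map it induces on $\varinjlim V_i$. For a Hilbert space $\cH$, we put $V\hot\cH:=\varinjlim (V_i\hot\cH)$, where $\hot$ is the Hilbert tensor product.

\begin{lem}
\label{lem:Baire}
Let $V'\xrightarrow{\alpha}V\xrightarrow{\beta}V''$ be morphisms of ind-Hilbert spaces which form an exact sequence on the limits. Then $V'\hot\cH\to V\hot\cH\to V''\hot\cH$ is exact. Consequently, $\hot\,\cH$ preserves quasi-isomorphisms.
\end{lem}
\pf
Let $x\in V_i\hot\cH$ represent an element of the kernel. Choose a representative $\beta_{ij}:V_i\to V''_j$ with $(\beta_{ij}\otimes1)x=0$. Put $K=\Ker\beta_{ij}$, so that $x\in K\hot\cH$. Let $\iota_n:K\to V_n$ be the transition map. For each of the countably many representatives $\alpha_{mn}:V'_m\to V_n$ with $n\geq i$, consider the Hilbert space
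\[
E_{mn}=\{(z,v)\in K\oplus V'_m\mid \iota_nz=\alpha_{mn}v\}.
\]
The images of the projections $E_{mn}\to K$ cover $K$. One of them is not meagre, so that projection is surjective by the open mapping theorem. Since $E_{mn}$ is a Hilbert space, there is a bounded linear section $z\mapsto(z,sz)$. Then $(s\otimes1)x$ is a preimage of $x$. For the last claim, apply this to the mapping cone.
\qed

\subsubsection{Coherent sheaves}
\label{ss:coh}

The local ring $\cO=\cO_{X,x}$ is the limit of the Bergman spaces $A_i$ of shrinking balls, and $\cO\hot\ell^2\Gamma=\cO_X(\LL)_x$. Let $\cF=\cO^r/\mathcal R$ be a finitely generated module. By Cartan's closedness theorem, $A_i^r\cap\mathcal R$ is closed in $A_i^r$. The quotients make $\cF$ an ind-Hilbert space. Linear maps and differential operators lift to free modules, so they are morphisms. In particular, the structure does not depend on the presentation. Lemma \ref{lem:Baire}, applied to a presentation, gives
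\begin{equation}
\label{eq:coh}
\cF\hot\ell^2\Gamma=\cF\otimes_{\cO}\cO_X(\LL)_x .
\end{equation}
Applying it once more, we see that $\cO_X(\LL)$ is flat over $\cO_X$, as is known from \cite{CD,Ey1}. Hence $\DR^{(2)}$ is defined on the filtered derived category.

\begin{lem}
\label{lem:push}
Let $g:X'\to X$ be a projective morphism, and let $\cM$ be a bounded complex of $\cD_{X'}$-modules with good filtrations. There is a natural filtered isomorphism $\DR^{(2)}(g_+\cM)\simeq Rg_*\DR^{(2)}(\cM)$. It is compatible with $Rg_*\DR(\cM)\otimes\LL\simeq Rg_*(\DR(\cM)\otimes\LL)$.
\end{lem}
\pf
The filtered de Rham functor commutes with direct images \cite[\S2.3]{Sa1}. So we need the natural morphism $g_+\cM\otimes\cO_X(\LL)\to g_+(\cM\otimes\cO_{X'}(\LL))$ to be a filtered isomorphism. After taking $\Gr^F$, this reduces to
\[
Rg_*\cF\otimes\cO_X(\LL)\simeq Rg_*\bigl(\cF\otimes\cO_{X'}(\LL)\bigr)
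\]
for coherent $\cF$ (cf.\ \cite{CD}). The claim is local on $X$, and we may take $X'=\PP^m\times X$. Near a fiber, $\cF$ has resolutions of any length by sums of sheaves $\cO(a)$. For $\cO(a)$, the computation of the direct image by Laurent series is valid for functions with values in a Hilbert space. The compatibility follows from naturality with respect to $\cO_X\otimes\LL\to\cO_X(\LL)$.
\qed

\subsection{Hodge modules}

\subsubsection{Results of Saito}

We use the following facts.
\begin{description}
\item[(S1)] A polarized pure Hodge module is the orthogonal sum of its components with strict support. A module with strict support $Z$ is equivalent to a polarized variation of Hodge structure, with quasi-unipotent local monodromy, on a smooth Zariski open subset of $Z$ \cite[Theorem 3.21]{Sa2}.
\item[(S2)] Let $g$ be projective with a relatively ample class $\xi$, and let $M$ be polarized of weight $w$. Then $g_+(\cM,F)$ is strict, $\cH^jg_+M$ is pure of weight $w+j$, and $\xi^j:\cH^{-j}g_+M\to\cH^jg_+M(j)$ is an isomorphism. The induced pairings polarize the primitive parts \cite[Theorem 5.3.1]{Sa1}.
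\item[(S3)] Let $M$ be polarized of weight $w+1$, and let $t$ be a holomorphic function. Let $\Psi=\psi_{t,1}M$ be the unipotent nearby cycle module, with the monodromy filtration $W$ of the nilpotent operator $N$, centered at $w$. It carries a pairing for which $W$ is self-dual, and which polarizes the primitive parts of $\Gr^W\Psi$ \cite[\S5.2]{Sa1}. Projective direct images of $\Psi$ are strict, and their cohomology modules commute with $\psi_{t,1}$ \cite[Theorem 2.14]{Sa2}.
\end{description}

In the situation of (S2), Deligne \cite{De3} constructs from $\xi$ a canonical splitting
\begin{equation}
\label{eq:split}
g_+M\simeq\bigoplus_j\cH^jg_+M[-j].
\end{equation}
His construction commutes with $t$-exact functors. Applied to the Rees modules and to the real constructible complexes, it gives splittings which agree under $\DR$. By Lemma \ref{lem:push}, the resulting decomposition of $H^k_{(2)}(M)$ respects $F$ and the real structure.

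\subsubsection{Resolution of the support}
\label{ss:res}

Let $M$ be polarized with compact strict support $Z$. Choose a nowhere dense closed analytic subset $Z_1\subset Z$ outside which $Z$ is smooth and $M$ is a variation of Hodge structure. After shrinking $X$ around $Z$, there is a composition $X'\to X$ of blow ups along smooth centers over $Z_1$ with the following property \cite{Wl}: the strict transform $Y$ of $Z$ is smooth, and the inverse image of $Z_1$ in $Y$ is a simple normal crossing divisor. The manifold $Y$ is compact and K\"ahler.

Let $f:Y\to X$ be the induced morphism, and let $M_Y$ be the polarized Hodge module on $Y$ which extends the variation. By (S1), $M$ is a component of $\cH^0f_+M_Y$. Hence (\ref{eq:split}) shows that
\begin{equation}
\label{eq:summand}
H^k_{(2)}(M)\ \text{is a direct summand of}\ H^k_{(2)}(M_Y),
\end{equation}
compatibly with $F$, with the real structure and with the action of $H^2(X,\R)$. The same holds for the cohomology of each $F^p\DR^{(2)}$. The inclusion preserves $Q$, because a pairing on an intersection complex is determined on a dense open subset.

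\section{De Rham complexes and $L^2$-complexes}
\label{sec:comp}

\subsection{Setting}

Let $Y$ be a compact K\"ahler manifold of dimension $n$. Let $H=\bigcup H_i$ be a simple normal crossing divisor, and put $Y^\circ=Y\setminus H$. Let $M_Y$ be the Hodge module associated with a polarized variation of Hodge structure $(E=\bigoplus E^{r,s},\nabla)$ on $Y^\circ$. We use the Hodge metric on $E$, and a complete K\"ahler metric of Poincar\'e type on $Y^\circ$.

Let $\cL$ be the complex of sheaves on $Y$ of the $E$-valued forms $u$ such that $u$ and $\nabla u$ are $L^2$ locally on $Y$. A form of degree $n+k$ is placed in degree $k$. A section of $E^{r,s}\otimes\Omega^{a,b}$ has \emph{type} $(r+a,s+b)$. The subcomplex $F^p\cL$ consists of the forms whose components have types $(p',q')$ with $p'\geq p$. Replacing $E$ with $E\otimes\LL$, we obtain $(\cL^{(2)},F)$.

\subsubsection{The real blow up}

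Let $\sigma_i$ be the canonical section of $\cO(H_i)$, with a metric such that $|\sigma_i|<1$. Put $\psi_i=-1/\log|\sigma_i|$. Let $Y^\sharp$ be the closure of the graph of all the ratios $\psi_i/\psi_j:Y^\circ\to[0,\infty]$ in the product of $Y$ and these intervals. Let $\rho:Y^\sharp\to Y$ be the projection. This is the space of \cite[\S5.1]{Mo}.

Suppose that $y$ lies exactly on $H_1,\ldots,H_m$. For a permutation $\tau$ of $\{1,\ldots,m\}$, put $t_i=\psi_{\tau(i)}/\psi_{\tau(i+1)}$ for $i<m$. The fiber $\rho^{-1}(y)$ is the union of the closed cubes
\[
K_\tau=\{0\leq t_1,\ldots,t_{m-1}\leq 1\}.
\]
It is stratified according to which of the $t_i$ vanish. For a non-empty set $A$ of permutations, $K_A=\bigcap_{\tau\in A}K_\tau$ is a face of a cube, obtained by setting some of the $t_i$ equal to $1$. Let $o_A\in K_A$ be the point where the remaining $t_i$ vanish.

Imposing the $L^2$-conditions locally on $Y^\sharp$, we obtain filtered complexes $\cL_\sharp$ and $\cL_\sharp^{(2)}$ on $Y^\sharp$. Since the forms $d\log\psi_i$ are bounded, $Y^\sharp$ has partitions of unity with bounded differentials \cite[Lemma 5.6]{Mo}. Hence the terms of $F^p\cL_\sharp$ and $F^p\cL^{(2)}_\sharp$ are soft. Their direct images are $F^p\cL$ and $F^p\cL^{(2)}$.

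\subsubsection{The theorem of Mochizuki}

\begin{thm}[{\cite[Theorems 5.2 and 5.8]{Mo}}]
\label{thm:Mo}
There is a decreasing family of subcomplexes $F^p\cW\subset\rho^{-1}F^p\DR(M_Y)$ with the following properties.
\begin{description}
\item[(i)] The terms of the stalks of $F^p\cW$ along $\rho^{-1}(y)$ are $\cO_{Y,y}$-submodules which depend only on the stratum. Over $Y^\circ$, we have $F^p\cW=F^p\DR(M_Y)$.
\item[(ii)] $F^p\cW\subset F^p\cL_\sharp$.
\item[(iii)] The morphisms $F^p\DR(M_Y)\leftarrow R\rho_*F^p\cW\to F^p\cL$ are isomorphisms in the derived category.
\end{description}
\end{thm}

In \cite{Mo}, this is stated for the Rees constructions, which are complexes on $\C_\lambda\times Y^\sharp$. Property (i) is part of their definition in \cite[\S4.4, \S5.2.2]{Mo}. The morphisms are $\C^*$-equivariant \cite[Remarks 5.4 and 5.10, \S6.5.3]{Mo}. To obtain the form above, take germs along $\lambda=0$. The part of a given weight is a direct summand, cut out by averaging over the circle. Evaluation at $\lambda=1$ identifies it with a step $F^p$.

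\subsection{The comparison on the covering}

\begin{thm}
\label{thm:comp}
There is an isomorphism $(\DR^{(2)}(M_Y),F)\simeq(\cL^{(2)},F)$ in the filtered derived category of sheaves of $\cN$-modules. On cohomology, it is compatible with the real structures.
\end{thm}
\pf
Put $F^p\cW^{(2)}=F^p\cW\otimes_{\rho^{-1}\cO_Y}\rho^{-1}\cO_Y(\LL)$. By flatness, it is contained in $\rho^{-1}F^p\DR^{(2)}(M_Y)$. The formula $dz\wedge u=\nabla(zu)-z\nabla u$ shows that $F^p\cW$ is stable under multiplication by holomorphic forms. Hence $F^p\cW^{(2)}$ is a subcomplex. Sections of $\cO_Y(\LL)$ are locally bounded, so (ii) gives $F^p\cW^{(2)}\subset F^p\cL_\sharp^{(2)}$. We obtain $\cN$-linear morphisms
\begin{equation}
\label{eq:roof}
F^p\DR^{(2)}(M_Y)\longleftarrow R\rho_*F^p\cW^{(2)}\longrightarrow F^p\cL^{(2)},
\end{equation}
compatible with the change of $p$. We check that they are isomorphisms at a point $y$, near which we trivialize $\LL$.

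By proper base change, the stalk of $R\rho_*$ is the cohomology of $\rho^{-1}(y)$. A sheaf which is constant on each stratum has no higher cohomology on $K_A$, and its space of sections is its stalk at $o_A$. Indeed, the radial contraction to $o_A$ preserves the strata until it reaches $o_A$. Soft sheaves are also acyclic on $K_A$. Thus the stalks in (\ref{eq:roof}), and those in Theorem \ref{thm:Mo} (iii), are computed by the \v Cech complexes of the finite closed covering $\{K_\tau\}$.

For Theorem \ref{thm:Mo} (iii), the terms of these complexes and the maps between them are
\begin{equation}
\label{eq:cech}
F^p\DR(M_Y)_y\longleftarrow (F^p\cW)_{o_A}\longrightarrow\Gamma(K_A,F^p\cL_\sharp).
\end{equation}
The first two consist of finitely generated $\cO_{Y,y}$-modules, so they are ind-Hilbert by \S\ref{ss:coh}. The third is the limit, over a countable basis of neighbourhoods $O$ of $K_A$ in $Y^\sharp$, of the Hilbert spaces
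\[
\bigl\{u\in F^p\ \big|\ u\ \text{and}\ \nabla u\ \text{are $L^2$ on}\ O\cap Y^\circ\bigr\}
\]
with the graph norm. The differentials, the restriction maps and the left arrow of (\ref{eq:cech}) are morphisms of ind-Hilbert spaces. For the right arrow, choose generators $u_1,\ldots,u_r$ of a term of $(F^p\cW)_{o_A}$. By (ii), $u_i$ and $\nabla u_i$ are $L^2$ near $K_A$. By Cauchy's estimate, the graph norm of $\sum g_iu_i$ on a small $O$ is bounded by the Bergman norms of the $g_i$. So this arrow is a morphism too.

Now apply $\hot\,\ell^2\Gamma$. By (\ref{eq:coh}), the first two terms of (\ref{eq:cech}) become $F^p\DR^{(2)}(M_Y)_y$ and $(F^p\cW^{(2)})_{o_A}$. The third becomes $\Gamma(K_A,F^p\cL^{(2)}_\sharp)$, as one sees by expanding in an orthonormal basis of $\ell^2\Gamma$. By Lemma \ref{lem:Baire}, the morphisms (\ref{eq:roof}) are isomorphisms. The unfiltered statement follows by passing to the limit over $p$.

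Finally, the composite $P\otimes\LL\to\DR^{(2)}(M_Y)\simeq\cL^{(2)}$ factors through $\cL\otimes\LL$, by the isomorphism $P_{\C}\simeq\cL$ of Theorem \ref{thm:Mo}. That isomorphism is real on $Y^\circ$. It is therefore real on $Y$, because $P$ is an intersection complex.
\qed

\section{Mixed Hodge structure}
\label{sec:MHS}

\subsection{The normal crossing case}

We keep the notation of \S\ref{sec:comp}, and let $w$ be the weight of $M_Y$.

\begin{prop}
\label{prop:nc}
Theorems {\rm\ref{thm:A}}, {\rm\ref{thm:B}} and {\rm\ref{thm:C}} hold for $M_Y$ on $Y$.
\end{prop}

The proof occupies \S\ref{ss:dec}--\S\ref{ss:end}. Let $\cE$ be the Hilbert space of $E$-valued $L^2$-forms on the covering of $Y^\circ$. Let $D$ be the maximal extension of $\nabla$. By Theorem \ref{thm:comp}, the filtered complex $\Dom D=\Gamma(Y,\cL^{(2)})$ represents $R\Gamma(Y,\DR^{(2)}(M_Y))$.

\subsubsection{Decomposition of the complex}
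\label{ss:dec}

Write $D=D'+D''$, with $D'$ of type $(1,0)$ and $D''$ of type $(0,1)$. We have Deligne's K\"ahler identities, and in particular $\Delta=2\Delta'=2\Delta''$ \cite[\S2]{Zu}. The metric is complete, so $D+D^*$, $D'+D'^*$, $D''+D''^*$ and their powers are essentially self-adjoint \cite{Ch}. Hence the spectral projections of $\Delta$ preserve the types, and they commute with $D'$, $D''$ and their adjoints.

Put $\Harm=\Ker\Delta$. On $\Harm^\perp$, consider the injective operator $T=(\Delta/2)^{1/2}$. The operators $a=D'T^{-1}$ and $b=D''T^{-1}$ are bounded, they commute with $T$, and
\[
a^2=b^2=ab+ba=ab^*+b^*a=0,\qquad aa^*+a^*a=bb^*+b^*b=1 .
\]
Therefore $\Harm^\perp=R\oplus aR\oplus bR\oplus abR$, where $R=\Ker a^*\cap\Ker b^*$ is graded by the types. Since $D=(a+b)T$, the complex $\Dom D$ is the direct sum
\begin{equation}
\label{eq:squares}
\Harm\ \oplus\ \bigl[R_1\longrightarrow(a+b)R\bigr]\ \oplus\ \bigl[aR_1\longrightarrow abR\bigr],
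\qquad R_1=R\cap\Dom T .
\end{equation}
This decomposition is compatible with $F$. Indeed, $(a+b)r+ar'$ lies in $F^p$ if and only if $r\in F^p$ and $r'\in F^{p-1}$. Each bracket is a direct sum, over the types of $R$, of complexes on which $F$ has a single jump. It follows that $H^k(F^p\Dom D)\to H^k(\Dom D)$ is injective. We also obtain
\begin{equation}
\label{eq:H}
H^k_{(2)}(M_Y)=\Harm^k\ \oplus\ (a+b)\bigl(R^{k-1}/TR_1^{k-1}\bigr)\ \oplus\ ab\bigl(R^{k-2}/TR_1^{k-2}\bigr).
\end{equation}

Conjugation exchanges $a$ and $b$, so it preserves the three summands. A class of type $(p,q)$ in $R/TR_1$ gives a class of type $(p,q)$ for $(F,\overline F)$ in the second summand, and of type $(p+1,q+1)$ in the third. The summands are thus Hodge structures of weights $w+k$, $w+k-1$ and $w+k$. This proves Theorem \ref{thm:C} for $M_Y$.

\begin{example}
\label{ex}
Let $Y$ be an elliptic curve with its universal covering, and let $M_Y$ be constant, so that $w=1$. Then $R^{-1}=L^2(\C)$, on which $T$ is not surjective. Hence $H^0_{(2)}(M_Y)$ has a non-zero summand of weight $0$.
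\end{example}

\subsubsection{Finiteness}

\begin{lem}
\label{lem:fin}
$\Harm^k$ is a finitely generated Hilbert $\cN$-module, and $\HH^k(M_Y)=\Harm^k\otimes_{\cN}\cU$.
\end{lem}
\pf
For a $\C\Gamma$-module $B$, let $\underline B$ be the associated local system. The terms of $\cL$ are fine and $Y$ is compact. So $B\mapsto\Gamma(Y,\cL\otimes\underline B)$ is exact and commutes with direct sums. Hence $\cE_c=\Gamma(Y,\cL\otimes\underline{\C\Gamma})$ is a complex of flat $\C\Gamma$-modules, and $\Gamma(Y,\cL\otimes\LL)=\cE_c\otimes_{\C\Gamma}\ell^2\Gamma$.

Since $\cL\simeq P_{\C}$, there is a quasi-isomorphism $C(P)\to\cE_c$ from the free complex of \S\ref{ss:U}. By flatness and Theorem \ref{thm:comp}, it induces a quasi-isomorphism
\[
\varphi:C(P)\otimes_{\C\Gamma}\ell^2\Gamma\longrightarrow\Dom D .
\]
The generators are sent to forms with compact support in the covering of $Y$. Their translates have bounded overlap, so $\varphi$ is bounded for the graph norm. The cone of $\varphi$ is an exact complex of Hilbert $\cN$-modules, and hence it has a bounded contraction. Thus $\varphi$ is a bounded homotopy equivalence, and it identifies the reduced cohomology groups. The reduced cohomology of $\Dom D$ is $\Harm$, and the claim follows from \S\ref{ss:U}.
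\qed

\subsubsection{End of the proof of Proposition \ref{prop:nc}}
\label{ss:end}

By Lemma \ref{lem:fin}, the last two summands of (\ref{eq:H}) vanish after $\otimes_{\cN}\cU$. This proves Theorem \ref{thm:A} for $M_Y$.

Let $\omega$ be a K\"ahler form on $Y$. We may choose the Poincar\'e type form as $\omega+d\alpha$, where $\alpha$ is bounded for it \cite[\S6.2]{Mo}. Multiplication by $\alpha$ is a homotopy on $\Dom D$, so the two forms act in the same way on cohomology. The pairing $Q$ is given by integration of $L^2$-forms, because both pairings on the intersection complex $\cL$ extend the same pairing on $Y^\circ$. The Lefschetz decomposition preserves $\Harm$, and the Hodge--Riemann relations hold pointwise. This proves Theorem \ref{thm:B} for $M_Y$.
\qed

\subsection{The pure case}
\label{ss:pure}

Let $M$ be pure of weight $w$ with compact support on $X$. By (S1), we may assume that it has strict support. The assertions of Theorems \ref{thm:A} and \ref{thm:C} pass to direct summands which are compatible with $F$ and with the real structure. Hence they hold for $M$, by (\ref{eq:summand}) and Proposition \ref{prop:nc}. For the same reason, $Q$ and the cup products with real $(1,1)$-classes are compatible with the Hodge structures on $\HH^\bullet(M)$.
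\qed

\subsection{The mixed case}
\label{ss:mixed}

Let $M$ be mixed, and consider the bifiltered complex $K=R\Gamma(X,\DR^{(2)}(M))\otimes_{\cN}\cU$. By the flatness of $\cO_X(\LL)$, the filtered complex $\Gr^W_jK$ is the one associated with $\Gr^W_jM$. By \S\ref{ss:pure}, its differential is strict for $F$, and its $k$-th cohomology is a Hodge structure of weight $j+k$. The complex $\Gr_F^p\Gr^W_jK$ is acyclic for $|p|$ large, so we may assume that $F$ is finite. The spectral sequence of $W$ has a real structure, since it is also that of $(P\otimes\LL,W)$.

These are the properties of a mixed Hodge complex used in \cite[8.1.9]{De2}. The proof given there rests on the lemma on two filtrations and on \cite[1.2.10]{De1}, both of which hold in any abelian category. It gives the mixed Hodge structure on $\HH^k(M)$ and the two degenerations. It also shows that the Hodge structure on $E_2=\Gr^W\HH^\bullet(M)$ is induced by that on $E_1$. This proves Theorem \ref{thm:A}.
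\qed

The proof applies equally to a bounded complex $M^\bullet$ of mixed Hodge modules with compact support. We use the filtration $W_j(M^\bullet)^i=W_{j+i}M^i$, whose graded pieces are $\bigoplus_i\Gr^W_{j+i}M^i[-i]$. A bijective morphism of mixed Hodge structures is an isomorphism. So $\HH^k$ is a cohomological functor from the derived category to mixed Hodge structures over $\cU$.

\section{Hard Lefschetz Theorem}
\label{sec:HL}

We shall prove Theorem \ref{thm:B} in \S\ref{ss:red}, after two lemmas on the defect.

\subsection{Estimates for the defect}

\subsubsection{Small perturbations}

The first lemma is a version of a familiar rescaling argument (cf.\ \cite{dCM}). Positivity is not an open condition over $\cU$, so the conclusion is weaker than in finite dimension.

\begin{lem}
\label{lem:limit}
Let $(V,Q)$ be as in {\rm\S\ref{ss:HLS}}, with two operators $L_0$ and $L_1$. Let $G$ be a finite increasing filtration by graded Hodge substructures such that
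\[
L_0G_j\subset G_j,\qquad L_1G_j\subset G_{j+2},\qquad Q(G_i,G_j)=0\quad(i+j<0).
\]
Suppose that $\Gr^GV$ is polarized by $L_0+L_1$. Then $(V,L_0+\epsilon L_1)$ satisfies the Lefschetz condition for all $\epsilon>0$ outside a countable set, and its defect tends to $0$ with $\epsilon$.
\end{lem}
\pf
Split $G$ compatibly with the degrees and the Hodge types. Let $g_t$ act by $t^j$ on the $j$-th summand, where $\epsilon=t^2$. Then $g_t^{-1}(L_0+\epsilon L_1)g_t$ and $Q(g_t\,\cdot\,,g_t\,\cdot\,)$ are polynomials in $t$, whose constant terms are the operator and the pairing on $\Gr^GV$. So $q_k$ is isometric to a form $A(t)=A_0+tA_1+\cdots+t^mA_m$, where the $A_i$ are self-adjoint affiliated operators and $A_0$ is invertible.

If $A(t)x=0$, then $(x,tx,\ldots,t^{m-1}x)$ is an eigenvector, with eigenvalue $t^{-1}$, of a companion matrix independent of $t$. Eigenspaces for distinct scalars are linearly independent. So only countably many of them are non-zero, which proves the first claim.

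Given $\eta>0$, the positive part of $A_0$ has a submodule of codimension less than $\eta$ on which all the $A_i$ are bounded and $A_0\geq c>0$. For small $t$, $A(t)$ is positive there. The same applies to the negative part. Hence the signature $s_k(t)$ of $q_k$ tends to $s_k(0)$. By the Lefschetz decomposition, the signature on $V^{-k}_{\rm prim}$ is $s_k(t)\pm s_{k+2}(t)$, with a fixed sign. The dimension of $V^{-k}_{\rm prim}$ does not depend on $t$, and it equals this signature at $t=0$. The second claim follows.
\qed

\subsubsection{Cohomology of a differential}

For $\Gamma=\{1\}$ and $\delta=0$, the next lemma is the main point of \cite[4.2.2]{Sa1} and \cite[4.5]{GN}.

\begin{lem}
\label{lem:diff}
Let $(V,N,L,Q)$ be bigraded, with the Lefschetz condition for both $N$ and $L$, and with defect $\delta$. Let $d$ be a morphism of Hodge structures of bidegree $(1,1)$ with $d^2=0$. Suppose that $d$ commutes with $N$ and $L$, and that it is self-adjoint for $Q$ up to sign. Then there is an $SL_2\times SL_2$-stable Hodge substructure $S\subset\Ker d$ such that the cokernel of $S\to\Ker d/\Image d$ has dimension at most $5\delta$.
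\end{lem}
\pf
Under conjugation, $d$ is a highest weight vector of weight $(1,1)$. It generates a copy of $\C^2\boxtimes\C^2$, spanned by its four conjugates under the Weyl elements. By the definition of $h$, the adjoint $d^*$ for $h$ is, up to sign, the conjugate by the product of the Weyl elements.

The anticommutator defines an equivariant map from
\[
\mathrm{Sym}^2(\C^2\boxtimes\C^2)=(\mathrm{Sym}^2\C^2\boxtimes\mathrm{Sym}^2\C^2)\oplus\C
\]
to the endomorphisms of $V$. Since $d^2=0$, it vanishes on the first summand. Hence $\Box=dd^*+d^*d$ commutes with $SL_2\times SL_2$.

Put $K=\Ker d\cap\Ker d^*\subset\Ker\Box$. Since $d$ and $d^*$ have the same rank, $\dim K\geq\dim(\Ker d/\Image d)$. The submodule $K\cap\Image d$ is isotropic for $h$, so its dimension is at most $\delta$. Therefore the cokernel of $K\to\Ker d/\Image d$ has dimension at most $\delta$.

For $x,y\in\Ker\Box$, we have $h(dx,dy)+h(d^*x,d^*y)=0$. So $(d,d^*)$ maps $\Ker\Box$ to an isotropic submodule of $V\oplus V$. In particular, $d$ has rank at most $2\delta$ on $\Ker\Box$. The same is true of its conjugates, because $\Ker\Box$ is stable. Let $S$ be the common kernel of the four conjugates. It is stable, and it is cut out of $K$ by two of them. Thus $\dim K/S\leq4\delta$, and the claim follows.
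\qed

\subsection{Reduction to the normal crossing case}
\label{ss:red}

We may assume that $M$ has strict support $Z$. We argue by induction on $\dim Z$, the case of a point being clear. We use the notation of \S\ref{ss:res}.

\subsubsection{A degeneration}

Starting from $X\times\PP^1$, blow up successively the centers of $X'\to X$, placed in the strict transforms of $X\times\{0\}$. We obtain a manifold $\cX$ with a projective morphism $g:\cX\to X$ and a map $t:\cX\to\PP^1$. It agrees with $X\times\PP^1$ over $t\neq0$ and over $X\setminus Z_1$. The fiber $t^{-1}(0)$ contains $X'$, and hence $Y$.

There is a $g$-ample line bundle of the form $\cO(-E_0)\otimes t^*\cO(c)$, where $E_0$ is a divisor supported in $t^{-1}(0)$. Let $\xi$ be its first Chern class. After shrinking $X$, the class
\[
\omega_\epsilon=g^*\omega+\epsilon\xi
\]
is K\"ahler for small $\epsilon>0$.

Extend the pull back of $M$ to $X\times\C^*$ to a polarized Hodge module of weight $w+1$ on $\cX$, by (S1). Let $\Psi$ be its unipotent nearby cycle module along $t=0$. It has compact support. Nearby cycles depend only on the locus $t\neq0$, where the family is constant. So (S3) gives
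\[
g_+\Psi\simeq M,
\]
and $N$ acts on it by zero. This isomorphism preserves the pairings, because it does so over $X\setminus Z_1$. By Lemma \ref{lem:push}, it induces $\HH^\bullet(\Psi)\simeq\HH^\bullet(M)$, compatibly with $F$ and the real structure. The class $\xi$ vanishes on $X\times\C^*$, so it acts by zero on the nearby cycles. Hence $\omega_\epsilon$ acts on $\HH^\bullet(\Psi)$ as $L_\omega$, for every $\epsilon$.

\subsubsection{The $E_1$-term}

By Theorem \ref{thm:A}, the weight spectral sequence of $\Psi$ degenerates at $E_2$. Its $E_1$-term is
\[
V=\bigoplus_{j,k}\HH^k\bigl(\Gr^W_{w-j}\Psi\bigr).
\]
It is bigraded by $(j,k)$, and it carries the operators $N$ and $L_{\omega_\epsilon}$ and a pairing. The differential $d=d_1$ is a morphism of Hodge structures of bidegree $(1,1)$, and it commutes with both operators. It is self-adjoint up to sign because $W$ is self-dual, as in \cite[5.3.4]{Sa1}.

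\begin{lem}
\label{lem:E1}
For small $\epsilon>0$ outside a countable set, $V$ satisfies the Lefschetz condition for $N$ and $L_{\omega_\epsilon}$. Its defect $\delta(\epsilon)$ tends to $0$ with $\epsilon$.
\end{lem}
\pf
By (S3), the condition holds for $N$. By (S3) and (S1), it remains to consider $(\HH^\bullet(M'),L_{\omega_\epsilon})$ for each component $M'$ with strict support of a primitive part of $\Gr^W\Psi$. Over $X\setminus Z_1$, we have $\Psi=M$. So one component is the direct image of $M_Y$, and the others are supported in $g^{-1}(Z_1)$. The first has defect $0$ by Proposition \ref{prop:nc}, since $\omega_\epsilon$ is K\"ahler on $Y$.

Let $M'$ be one of the others, and let $G$ be the perverse Leray filtration of $\HH^\bullet(M')$ for $g$. By (\ref{eq:split}), it consists of Hodge substructures, and
\[
\Gr^G_i\HH^k(M')=\HH^{k-i}(\cH^ig_+M').
\]
By (S2), the $\xi$-primitive parts of $\bigoplus\cH^ig_+M'$ are polarized Hodge modules supported in $Z_1$. The induction hypothesis applies to them. So $\Gr^G\HH^\bullet(M')$ is polarized by the pair $(L_\omega,L_\xi)$, and hence by their sum. We conclude by Lemma \ref{lem:limit}, with $L_0=L_{g^*\omega}$ and $L_1=L_\xi$.
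\qed

\subsubsection{End of the proof of Theorem \ref{thm:B}}

For $\epsilon$ as in Lemma \ref{lem:E1}, let $S_\epsilon\subset V$ be given by Lemma \ref{lem:diff}. It satisfies both Lefschetz conditions. The map $S_\epsilon\to E_2$ commutes with $N$, and it takes $L_{\omega_\epsilon}$ to $L_\omega$. Write $E_2^{(j,k)}$ for the part of bidegree $(j,k)$. Then the cokernels of
\[
N^j:E_2^{(-j,k)}\to E_2^{(j,k)}\quad(j\geq0),\qquad
L_\omega^k:E_2^{(j,-k)}\to E_2^{(j,k)}\quad(k\geq0)
\]
have dimension at most $5\delta(\epsilon)$. These maps do not depend on $\epsilon$, so they are surjective.

Since $N=0$ on $E_2=\Gr^W\HH^\bullet(\Psi)$, we obtain $E_2^{(j,k)}=0$ for $j>0$. By duality, the same holds for $j<0$. Thus $E_2=\HH^\bullet(M)$, with its Hodge structure and its pairing. The surjection $L_\omega^k:\HH^{-k}(M)\to\HH^k(M)$ is an isomorphism, because the two modules are dual to each other.

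Now $S_\epsilon\to\HH^\bullet(M)$ is a bigraded map between representations of $SL_2\times SL_2$, and it commutes with the raising operators. So it is equivariant. It preserves $Q$, and hence the Hodge forms. The intersection of its image with the negative part of $\HH^\bullet(M)$ lifts to a negative definite submodule of $V$. Hence the defect of $\HH^\bullet(M)$ is at most $\delta(\epsilon)+5\delta(\epsilon)$. Letting $\epsilon\to0$, we see that $\HH^\bullet(M)$ is polarized.
\qed

\section{Proof of the corollaries}

\subsection{Proof of Corollary \ref{cor:sing}}
\label{ss:sing}

Embed $Z$ in a projective space by a multiple of a given ample class. The covering extends to a neighbourhood $X$ which retracts onto $Z$. The claim on intersection cohomology is then Theorem \ref{thm:B}. By \S\ref{ss:mixed}, each object $M$ of $D^b\mathrm{MHM}(Z)$ gives mixed Hodge structures $\HH^k(M)$. We take $M=j_*\R_{Z^\circ}$, where $j:Z^\circ\to Z$ is the inclusion \cite[\S4]{Sa2}.

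Let $g:Z'\to Z$ be a morphism of projective varieties, and let $M'\in D^b\mathrm{MHM}(Z')$. We claim that $\HH^k(M')\simeq\HH^k(g_*M')$ is an isomorphism of mixed Hodge structures. Factor $g$ through its graph. The filtered complex underlying $g_*M'$ is the filtered direct image \cite{Sa2,Sa4}, so Lemma \ref{lem:push} gives the compatibility with $F$.

For $W$, choose a triangle $M'_{\leq a}\to M'\to M'_{>a}$ whose outer terms have weights $\leq a$ and $>a$. Their groups $\HH^k$ have weights $\leq a+k$ and $>a+k$. So $W_{a+k}\HH^k(M')$ is the image of $\HH^k(M'_{\leq a})$, for any such triangle. A proper direct image preserves both conditions on the weights \cite[\S4.5]{Sa2}, and the claim follows.

In particular, the structure does not depend on the embedding. For a morphism of pairs, the pull back is induced by the morphism $j_*\R_{Z^\circ}\to g_*j'_*\R_{Z'^\circ}$ in $D^b\mathrm{MHM}(Z)$. So it is a morphism of mixed Hodge structures.
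\qed

\subsection{Proof of Corollary \ref{cor:sign}}
\label{ss:sign}

Suppose first that $M$ is pure with strict support, and take $f:Y\to X$ as in \S\ref{ss:res}. We use the cut-off argument of \cite{Gr,CX,JZ}. For $r\geq1$, let $\chi_r$ be a function on $\widetilde X$ which equals $1$ on the ball of radius $r$ around a base point, vanishes outside the ball of radius $2r$, and satisfies $|d\chi_r|\leq 2/r$. The forms $d\chi_r\wedge\beta$ are uniformly bounded, and their supports leave every compact set.

Pull these forms back to the covering of $Y^\circ$. The bounds persist, because the Poincar\'e type metric dominates a multiple of $f^*\omega$. For $u\in\Harm$, we obtain
\[
D(\chi_r\,\beta\wedge u)=\chi_r\,\omega\wedge u+d\chi_r\wedge\beta\wedge u\longrightarrow\omega\wedge u
\]
in $L^2$ as $r\to\infty$. So $L_\omega$ vanishes on $\HH^\bullet(M_Y)$, and hence on $\HH^\bullet(M)$. By Theorem \ref{thm:B}, $\HH^k(M)=0$ for $k\neq0$. The vanishing extends to all mixed $M$ by the weight filtration.

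By the degeneration in Theorem \ref{thm:A}, $H^k(X,\Gr_F^p\DR^{(2)}(M))\otimes_{\cN}\cU$ is zero for $k\neq0$, and it is $\Gr_F^p\HH^0(M)$ for $k=0$. The $L^2$-index theorem for a coherent sheaf $\cF$ \cite{CD,Ey1} states that
\[
\sum_k(-1)^k\dim_{\cU}\Bigl(H^k\bigl(X,\cF\otimes\cO_X(\LL)\bigr)\otimes_{\cN}\cU\Bigr)=\chi(X,\cF).
\]
Applying it to the terms of $\Gr_F^p\DR(M)$, we obtain $\chi(X,\Gr_F^p\DR(M))=\dim_{\cU}\Gr_F^p\HH^0(M)$.
\qed

\begin{thebibliography}{99}

\bibitem{AMW} D. Arapura, L. Maxim, B. Wang, \emph{Hodge-theoretic variants of the Hopf and Singer conjectures}, preprint (2023).

\bibitem{At} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque {\bf 32--33} (1976), 43--72.

\bibitem{CD} F. Campana, J.-P. Demailly, \emph{Cohomologie $L^2$ sur les rev\^etements d'une vari\'et\'e complexe compacte}, Ark. Mat. {\bf 39} (2001), 263--282.

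\bibitem{CX} J. Cao, F. Xavier, \emph{K\"ahler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature}, Math. Ann. {\bf 319} (2001), 483--491.

\bibitem{dCM} M. A. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005), 693--750.

\bibitem{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. {\bf 87} (1987), 217--252.

\bibitem{Ch} P. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. {\bf 12} (1973), 401--414.

\bibitem{De1} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem{De2} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES {\bf 44} (1974), 5--77.

\bibitem{De3} P. Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, in \emph{Motives}, Proc. Sympos. Pure Math. {\bf 55}, Part 1 (1994), 115--128.

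\bibitem{Di} P. Dingoyan, \emph{Some mixed Hodge structure on $l^2$-cohomology of covering of K\"ahler manifolds}, arXiv:1006.2784.

\bibitem{Ey1} P. Eyssidieux, \emph{Invariants de von Neumann des faisceaux analytiques coh\'erents}, Math. Ann. {\bf 317} (2000), 527--566.

\bibitem{Ey2} P. Eyssidieux, \emph{Towards a $L^2$ cohomology theory for Hodge modules on infinite covering spaces: $L^2$ constructible cohomology and $L^2$ de Rham cohomology for coherent $\cD$-modules}, arXiv:2203.06950.

\bibitem{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. {\bf 33} (1991), 263--292.

\bibitem{GN} F. Guill\'en, V. Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. {\bf 61} (1990), 133--155.

\bibitem{Je} B. Jean, \emph{$L^2$-cohomology of a variation of Hodge structure for an infinite covering of an open curve ramified at infinity}, arXiv:2211.11605.

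\bibitem{JZ} J. Jost, K. Zuo, \emph{Vanishing theorems for $L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and applications in algebraic geometry}, Comm. Anal. Geom. {\bf 8} (2000), 1--30.

\bibitem{KK1} M. Kashiwara, T. Kawai, \emph{Hodge structure and holonomic systems}, Proc. Japan Acad. Ser. A {\bf 62} (1986), 1--4.

\bibitem{KK2} M. Kashiwara, T. Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. RIMS {\bf 23} (1987), 345--407.

\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Mo} T. Mochizuki, \emph{$L^2$-complexes and twistor complexes of tame harmonic bundles}, arXiv:2204.10443.

\bibitem{PS} M. Popa, C. Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma {\bf 1} (2013), e1.

\bibitem{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS {\bf 24} (1988), 849--995.

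\bibitem{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS {\bf 26} (1990), 221--333.

\bibitem{Sa3} M. Saito, \emph{Decomposition theorem for proper K\"ahler morphisms}, Tohoku Math. J. {\bf 42} (1990), 127--147.

\bibitem{Sa4} M. Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. {\bf 316} (2000), 283--331.

\bibitem{Wl} J. W{\l}odarczyk, \emph{Resolution of singularities of analytic spaces}, Proc. G\"okova Geometry-Topology Conference 2008, 31--63.

\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. {\bf 109} (1979), 415--476.

\end{thebibliography}

\end{document}
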